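# On the Johnson filtration and the Y-filtration of homology cylinders

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Sigma$ be a compact oriented surface with one boundary component. The $Y$-filtration of Goussarov and Habiro induces a filtration on the Torelli group of $\Sigma$. We prove that, up to connected sums with homology 3-spheres, it defines the same topology as the Johnson filtration. More precisely, if a mapping class acts trivially on the $k(k+4)$-th nilpotent quotient of $\pi_1(\Sigma)$, then its mapping cylinder is $Y_k$-equivalent to the connected sum of the unit cylinder with a homology sphere. This holds over the integers, in every genus and every degree. It follows that the relations $J_n$ and $Y_k$ on 3-manifolds are cofinal modulo a group of homology spheres of rank one. It also follows that the Johnson homomorphisms detect all the odd-degree torsion that the Torelli group produces in the Lie algebra of homology cylinders.

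## 1. Introduction

Let $\Sigma$ be a compact, connected, oriented surface of genus $g\ge 0$ with one boundary component. Set $\pi:=\pi_1(\Sigma,\star)$, where $\star\in\partial\Sigma$, and $H:=H_1(\Sigma;\mathbb Z)$. The mapping class group $\mathcal M=\mathcal M(\Sigma)$ acts on the nilpotent quotients of $\pi$:
$$\rho_n:\mathcal M\longrightarrow \operatorname{Aut}(\pi/\Gamma_{n+1}\pi).$$
The kernels $\mathcal M[n]$ of these actions form the *Johnson filtration*, whose first term is the Torelli group $\mathcal I$. The *Johnson homomorphism* $\tau_n$ embeds $\mathcal M[n]/\mathcal M[n+1]$ into a free abelian group.

A second filtration comes from dimension three. The mapping cylinder construction $\mathbf c$ embeds $\mathcal I$ into the monoid $\mathcal{IC}$ of homology cylinders over $\Sigma$, whose unit is $U:=\Sigma\times[-1,+1]$. Goussarov and Habiro [Gou99, Hab00] filtered this monoid by the submonoids $Y_k\mathcal{IC}$ of those cylinders which are $Y_k$-equivalent to $U$. A finite-type invariant of degree less than $k$, whatever its coefficients, is constant on $Y_k$-equivalence classes. The quotients $Y_k\mathcal{IC}/Y_{k+1}$ make up the *Lie algebra of homology cylinders*, and $\mathbf c$ induces homomorphisms
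$$\operatorname{Gr}_k\mathbf c:\Gamma_k\mathcal I/\Gamma_{k+1}\mathcal I\longrightarrow Y_k\mathcal{IC}/Y_{k+1}.$$

The two filtrations look very different. The Johnson homomorphisms take values in torsion-free modules of tree diagrams. The groups $Y_k\mathcal{IC}/Y_{k+1}$ involve Jacobi diagrams with any number of loops, and their torsion is unknown in general. Part of this torsion comes from the Torelli group. This happens in degree one [Joh85, MM03], and in every odd degree when the genus is large [NSS24].

Faes, Massuyeau and Sato [FMS] ask for intrinsic descriptions of these groups and of the image of $\operatorname{Gr}\mathbf c$. They compute the torsion of $Y_3\mathcal{IC}/Y_4$ by means of the LMO functor, and they show that it all comes from $\mathcal I$ when $g\geq 4$. On mapping cylinders, their criterion for $Y_4$-triviality involves only the Casson invariant and $\tau_1,\dots,\tau_4$ [FMS, §8.2–8.3].

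In this article we show that the Johnson filtration plays the same role in all degrees. For $f\in\mathcal I$, let $S_f$ be the homology 3-sphere obtained by twisting a Heegaard splitting of $S^3$ by $f$.

**Theorem A.** (See Theorem 4.1.) *Let $k\ge2$. In any genus, every $f\in\mathcal M[k(k+4)]$ satisfies*
$$\mathbf c(f)\ \sim_{Y_k}\ U\,\#\,S_f.$$

The summand $S_f$ cannot be dropped, since the Casson invariant $\lambda$ is non-trivial on every term of the Johnson filtration when $g\geq 3$ [Hai97, §14].

Two compact oriented 3-manifolds are *$J_n$-equivalent* if they are related by a sequence of twists of the following kind. One cuts along an embedded surface with one boundary component, and reglues by an element of the $n$-th term of its Johnson filtration. It is known that $Y_n$-equivalence implies $J_n$-equivalence. In the other direction, $J_n$ has been studied for small $n$ [Pit08, MM13, Fae22, PR]. We obtain a converse in general. Let $\mathcal S$ be the monoid of oriented homology 3-spheres.

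**Theorem B.** (See Theorem 4.3.) *Let $k\ge3$ and $n\ge k(k+4)$. There is a subgroup $Z_{k,n}$ of $\mathcal S/Y_k$, on which $\lambda$ has finite kernel, such that for all compact, connected, oriented 3-manifolds $N,N'$,*
$$N'\sim_{J_n}N\quad\Longrightarrow\quad N'\sim_{Y_k}N\# S\ \text{ for some }\{S\}\in Z_{k,n}\quad\Longrightarrow\quad N'\sim_{J_k}N .$$

Thus the finite-type invariants of a 3-manifold are determined by the action of a Heegaard gluing map on nilpotent quotients of the surface group, up to a connected sum with a homology sphere. This applies to all loop degrees and to all coefficients. The Casson invariant determines the $Y_k$-class of that sphere up to finitely many possibilities.

Our last result concerns the Torelli Lie algebra.

**Theorem C.** (See Theorem 4.5.) *Let $k\ge3$ be odd, and set $n:=(k+1)(k+5)$. In any genus, $\operatorname{Gr}_k\mathbf c$ factors through $\rho_n(\Gamma_k\mathcal I)/\rho_n(\Gamma_{k+1}\mathcal I)$. In particular, if $f\in\Gamma_k\mathcal I$ gives a non-zero element of $Y_k\mathcal{IC}/Y_{k+1}$, torsion or not, then $\tau_j(f)\neq0$ for some $j<n$. For even $k\geq 4$, the same holds modulo a finite group of homology spheres.*

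After tensoring with $\mathbb Q$, these statements follow from earlier work, with better bounds. Kupers and Randal-Williams [KRW23] proved that the kernel of the rational Johnson homomorphism is stably central and $\operatorname{Sp}(H)$-invariant. Naef and Willwacher [NW26] then proved that it vanishes in degree $k\ge3$ for $g\ge3k$. These results say nothing about torsion, which is the subject of [FMS] and the new content here. Our proof of Theorem A uses neither of them, nor the LMO functor. We use [NW26] only to bound the group $Z_{k,n}$.

The proof follows the centrality arguments familiar from the congruence subgroup problem [BMS67]. We enlarge $\Sigma$ and push one foot of a new handle around $\Sigma$. These pushes do not belong to the Torelli group, but they generate a nilpotent group modulo $Y_k$-equivalence (§3). A mapping class deep in the Johnson filtration therefore commutes with them modulo $Y_k$. This forces the leading term of its mapping cylinder to be invariant under the whole symplectic group, and such a term comes from a homology sphere (§2).

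We do not settle the Goussarov–Habiro conjecture, and we do not compute the kernel of $\operatorname{Gr}_k\mathbf c$. The bound $k(k+4)$ is not optimal, and we do not know whether $Z_{k,n}$ is cyclic.

**Conventions.** The class of $x$ in a quotient is denoted by $\{x\}$. The lower central series of a group $G$ starts with $\Gamma_1G=G$. Homology has integer coefficients, and $\omega$ is the intersection form. The transvection along $x$ is $t_x(v):=v+\omega(v,x)\,x$. The symbol $\natural$ denotes the boundary connected sum of surfaces, of mapping classes or of homology cylinders. ∎

## 2. Homology cylinders fixed by the symplectic group

In this section, we recall what we need from clasper calculus. We then characterize the homology cylinders that are $Y_k$-equivalent to a connected sum $U\#S$.

### 2.1. The Y-filtration

The $Y_k$-equivalence of compact oriented 3-manifolds is generated by surgeries along connected graph claspers with $k$ nodes. We write $\operatorname{Gr}_j(\Sigma):=Y_j\mathcal{IC}/Y_{j+1}$.

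The following facts are due to Goussarov and Habiro [Gou99, Hab00]. See [HM12, §5–6] and [MM03], as well as [FMS, §2] for the formulation of (F2).

**(F1)** We have $Y_1\mathcal{IC}=\mathcal{IC}$. The quotient $\mathcal{IC}/Y_k$ is a group, and the $Y_j\mathcal{IC}/Y_k$ form a central series of it. The group $\mathcal M$ acts on $\mathcal{IC}$ by changing the boundary parametrization. This action preserves the product and the $Y_k$-equivalence, and it satisfies $h\cdot\mathbf c(f)=\mathbf c(hfh^{-1})$. The induced action on $\operatorname{Gr}_j(\Sigma)$ factors through $\operatorname{Sp}(H)$.

**(F2)** For $j\ge2$, surgery defines an $\operatorname{Sp}(H)$-equivariant surjection
$$\bigoplus_D H^{\otimes e(D)}\longrightarrow \operatorname{Gr}_j(\Sigma).$$
Here $D$ runs over the connected Jacobi diagrams with $j$ internal vertices and $e(D)$ totally ordered external vertices. Note that $e(D)\le j+2$. For $j=1$, there is an equivariant surjection $P^{\otimes3}\to\operatorname{Gr}_1(\Sigma)$, where the $\operatorname{Sp}(H)$-module $P$ is an extension of $H$ by $\mathbb Z/2$.

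**(F3)** The $Y_k$-equivalence is also generated by twists along embedded surfaces with one boundary component, by elements of the $k$-th term of the lower central series of their Torelli groups. Hence $\mathbf c(\Gamma_k\mathcal I)\subset Y_k\mathcal{IC}$, and $Y_k$ implies $J_k$. The action of a homology cylinder on $\pi/\Gamma_{k+1}\pi$ depends only on its $Y_k$-class.

In genus 0, the monoid $\mathcal{IC}$ is identified with $\mathcal S$. By (F1) and (F2), $\mathcal S/Y_k$ is a finitely generated abelian group. A trivalent graph has an even number of vertices, so (F2) also gives
$$Y_j\mathcal S/Y_{j+1}=0\qquad\text{for odd } j\ge3. \tag{2.1}$$
In any genus, connected sum with a homology sphere commutes with the action of $\mathcal M$, and $M\#S=M\circ(U\#S)=(U\#S)\circ M$.

### 2.2. Inserting homology cylinders into 3-manifolds

Let $N$ be a compact, connected, oriented 3-manifold. Let $e:U\to\operatorname{int}N$ be an orientation-preserving embedding. For $M\in\mathcal{IC}$, set
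$$N_{e,M}:=\big(N\setminus \operatorname{int}e(U)\big)\cup_\partial M .$$
If $M$ is obtained from $U$ by surgery along a family $G$ of graph claspers, then $N_{e,M}$ is obtained from $N$ by surgery along $e(G)$. So it has the homology type of $N$. Moreover,
$$M\sim_{Y_k}M'\ \Longrightarrow\ N_{e,M}\sim_{Y_k}N_{e,M'},\qquad\qquad N_{e,\,U\#S}=N\#S. \tag{2.2}$$

Fix a Heegaard embedding $\jmath:U\to S^3$. Put $S_M:=S^3_{\jmath,M}$, so that $S_f=S_{\mathbf c(f)}$.

From now on, $\Sigma':=\Sigma\,\natural\,\Sigma$. The two copies of $\Sigma$ are shrunk to disjoint subsurfaces $\Sigma_1,\Sigma_2$ of the interior of $\Sigma'$. Accordingly, $H':=H_1(\Sigma')$ is an orthogonal sum $H_{(1)}\oplus H_{(2)}$.

We embed $\Sigma'\times[-1,+1]=U\,\natural\,U$ into $U$ as follows. The first summand goes to $U$ minus a collar of its boundary. The second summand goes by $\jmath$ into a small ball of this collar. Insertion along this embedding defines a map
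$$r:\mathcal{IC}(\Sigma')\longrightarrow\mathcal{IC}(\Sigma)$$
which preserves the $Y_k$-equivalence and satisfies
$$r(M\,\natural\,M')=M\,\#\,S_{M'}. \tag{2.3}$$

### 2.3. A characterization of homology spheres

**Proposition 2.1.** *Let $\mathcal N$ be a subgroup of $\mathcal M(\Sigma')$ which surjects onto $\operatorname{Sp}(H')$. Let $M\in\mathcal{IC}(\Sigma)$ be such that $\mathcal N$ fixes the $Y_k$-class of $M\,\natural\,U$. Then $M\sim_{Y_k}U\#S_M$.*

*Proof.* We show by induction on $j\in\{1,\dots,k\}$ that $M\sim_{Y_j}U\#S$ for some $S\in\mathcal S$. For $j=1$, take $S=S^3$.

Assume the claim for some $j<k$. Choose $S'\in\mathcal S$ with $S\#S'\sim_{Y_k}S^3$, and put $M':=M\#S'$. Then $M'$ belongs to $Y_j\mathcal{IC}$. Since $M'\natural\,U=(M\,\natural\,U)\#S'$, the group $\mathcal N$ fixes the $Y_k$-class of $M'\natural\,U$. It therefore fixes
$$\{M'\natural\,U\}\in\operatorname{Gr}_j(\Sigma').$$
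By (F1), the action on $\operatorname{Gr}_j(\Sigma')$ factors through $\operatorname{Sp}(H')$. So this element is fixed by the whole of $\mathcal M(\Sigma')$.

There is a mapping class of $\Sigma'$ which carries $\Sigma_1$ to $\Sigma_2$ by the tautological identification. It transforms $M'\natural\,U$ into $U\natural\,M'$. Hence
$$M'\natural\,U\ \sim_{Y_{j+1}}\ U\natural\,M'.$$
Applying $r$ and using (2.3), we get $M'\sim_{Y_{j+1}}U\#S_{M'}$. Thus $M\sim_{Y_{j+1}}U\#S_{M'}\#S$, which completes the induction.

We now have $M\sim_{Y_k}U\#S$ for some $S$. Applying (2.2) to $\jmath$ shows that $S\sim_{Y_k}S_M$. □

## 3. Pushing a hole around the surface

In this section, we assume that $g\ge1$. We construct the subgroup $\mathcal N$ to which Proposition 2.1 will be applied.

### 3.1. The pushing homomorphism

Choose a non-separating simple closed curve $\alpha\subset\Sigma_2$, with homology class $a_0\in H_{(2)}$. Join $\alpha$ to $\partial\Sigma_1$ by an embedded arc whose interior misses $\alpha$ and $\Sigma_1$. Let $R$ be a regular neighborhood of the union of $\Sigma_1$, the arc and $\alpha$.

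The surface $R$ has genus $g$ and two boundary components, one of which is parallel to $\alpha$. Cap this component by a disk $\Delta$. The result is a surface $\Sigma^\circ$, which is $\Sigma_1$ with a collar added, and $\Delta$ lies in this collar.

Let $\Pi$ be the fundamental group of the unit tangent bundle of $\Sigma^\circ$, based at a vector at the center of $\Delta$. Pushing $\Delta$ around $\Sigma^\circ$ gives the Birman exact sequence [FM12, §4.2]
$$\Pi\longrightarrow\mathcal M(R)\longrightarrow\mathcal M(\Sigma^\circ)\longrightarrow1 .$$
Extending by the identity outside $R$, we obtain a homomorphism
$$\operatorname{Push}:\Pi\longrightarrow\mathcal M(\Sigma').$$

We regard $f\in\mathcal M$ as a mapping class of $\Sigma'$ supported in $\Sigma_1$. It acts on $\Pi$ by its differential, and
$$f\operatorname{Push}(\gamma)f^{-1}=\operatorname{Push}(f_*\gamma)\qquad\text{for all }\gamma\in\Pi. \tag{3.1}$$

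**Lemma 3.1.** *If $f\in\mathcal M[n]$ with $n\ge2$, then $\gamma\,(f_*\gamma)^{-1}\in\Gamma_{n+1}\Pi$ for every $\gamma\in\Pi$.*

*Proof.* A non-singular vector field on $\Sigma^\circ$ gives a decomposition $\Pi\simeq\pi\times\mathbb Z$, whose second coordinate is the winding number. In this decomposition, $\Gamma_{n+1}\Pi=\Gamma_{n+1}\pi\times\{0\}$.

The first coordinate of $\gamma\,(f_*\gamma)^{-1}$ lies in $\Gamma_{n+1}\pi$ by assumption. The second coordinate is the variation of the winding number of $\gamma$ under $f$, which is measured by the Chillingworth class of $f$. By Johnson [Joh80], this class is a contraction of $\tau_1(f)$. (In low genus, one first extends $f$ by the identity to a larger surface.) So it vanishes on $\mathcal M[2]$. □

### 3.2. The action in homology

The group $\operatorname{Push}(\Pi)$ is generated by the Dehn twist $T_\alpha$ and by the products $T_{\gamma'}T_{\gamma''}^{-1}$, where $\gamma',\gamma''\subset R$ cobound a pair of pants with the boundary of $\Delta$ [FM12, §4.2]. For suitable orientations, the classes of $\gamma'$ and $\gamma''$ lie in $a_0^\perp$ and differ by $\pm a_0$. It follows that
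$$\Pi\text{ preserves the flag }0\subset\mathbb Za_0\subset a_0^\perp\subset H'\text{ and acts trivially on its three quotients.} \tag{3.2}$$

Let $\mathcal N$ be the subgroup of $\mathcal M(\Sigma')$ generated by $\operatorname{Push}(\Pi)$ and $\mathcal M(\Sigma_2)$.

**Lemma 3.2.** *The group $\mathcal N$ surjects onto $\operatorname{Sp}(H')$.*

*Proof.* The image $\Lambda$ of $\mathcal N$ contains $\operatorname{Sp}(H_{(2)})$.

Let $x\in H_{(1)}$ be primitive. Represent it by a simple closed curve $\gamma'\subset\Sigma_1$, and let $\gamma''$ be a band sum of $\gamma'$ with $\partial\Delta$ in $R$. Then $T_{\gamma'}T_{\gamma''}^{-1}$ is a push, so $\Lambda$ contains $t_{x\pm a_0}t_x^{-1}$ for one choice of sign. The group $\operatorname{Sp}(H_{(2)})$ fixes $x$ and acts transitively on the primitive elements of $H_{(2)}$. Therefore
$$t_{x+a}\,t_x^{-1}\in\Lambda\qquad\text{for all primitive } x\in H_{(1)},\ a\in H_{(2)}. \tag{3.3}$$

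Choose $a,b\in H_{(2)}$ with $\omega(a,b)=1$. The element $u:=t_{x+b}t_x^{-1}$ of $\Lambda$ maps $a$ to $x+a+b$. So $t_{x+a+b}=u\,t_a\,u^{-1}$ belongs to $\Lambda$. Since $a+b$ is primitive, (3.3) gives $t_x\in\Lambda$. Using (3.3) again, we get $t_{x+a}\in\Lambda$ for all primitive $x\in H_{(1)}$ and $a\in H_{(2)}$.

Thus $\Lambda$ contains the transvections along the primitive elements of $H_{(1)}$, along those of $H_{(2)}$, and along their sums. These include the images of Lickorish's generators of $\mathcal M(\Sigma')$, for a system of curves adapted to the decomposition $\Sigma\,\natural\,\Sigma$. Hence $\Lambda=\operatorname{Sp}(H')$. □

### 3.3. Nilpotency modulo $Y_k$

Let $I$ be the augmentation ideal of $\mathbb Z[\Pi]$.

**Lemma 3.3.** *We have $I^{m_j}\cdot\operatorname{Gr}_j(\Sigma')=0$, where $m_1:=10$ and $m_j:=2j+5$ for $j\ge2$.*

*Proof.* Suppose that a $\Pi$-module $A$ has a filtration with $d$ quotients, on each of which $\Pi$ acts trivially. The tensor product filtration of $A^{\otimes e}$ then has $e(d-1)+1$ quotients. Each of them is a quotient of a sum of tensor products of trivial modules. Hence $I^{e(d-1)+1}$ annihilates $A^{\otimes e}$.

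By (3.2), we can take $d=3$ for $H'$. For the extension $P'$ of $H'$ by $\mathbb Z/2$ that appears in (F2), we can take $d=4$. The lemma now follows from (F2), with $e\le j+2$ for $j\ge2$ and $e=3$ for $j=1$. □

**Proposition 3.4.** *Let $k\ge2$. For every $\delta\in\Gamma_{k(k+4)+1}\Pi$, the mapping class $\operatorname{Push}(\delta)$ lies in the Torelli group of $\Sigma'$, and its mapping cylinder lies in $Y_k\mathcal{IC}(\Sigma')$.*

*Proof.* For $j\geq 1$, let $\Pi_j$ be the set of those $\delta\in\Pi$ such that $\operatorname{Push}(\delta)$ is in the Torelli group and $\mathbf c(\operatorname{Push}\delta)\in Y_j\mathcal{IC}(\Sigma')$. By (F1), this is a normal subgroup of $\Pi$. By (3.2), the image of $\Pi$ in $\operatorname{Sp}(H')$ is nilpotent of class at most 2. So $\Gamma_3\Pi\subset\Pi_1$.

The map $\delta\mapsto\{\mathbf c(\operatorname{Push}\delta)\}$ is an injective homomorphism
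$$\Pi_j/\Pi_{j+1}\longrightarrow\operatorname{Gr}_j(\Sigma').$$
By (F1), it is $\Pi$-equivariant for the conjugation action on its source. So taking the commutator with $\gamma\in\Pi$ in the source corresponds to multiplying by $\gamma-1$ in the target. Lemma 3.3 then shows that
$$\Gamma_m\Pi\subset\Pi_j\quad\Longrightarrow\quad\Gamma_{m+m_j}\Pi\subset\Pi_{j+1}.$$
By induction, $\Pi_k$ contains $\Gamma_m\Pi$ for
$$m=3+10+\sum_{j=2}^{k-1}(2j+5)=k^2+4k+1. \qquad\square$$

## 4. Mapping cylinders deep in the Johnson filtration

We now prove the theorems stated in the introduction.

### 4.1. The main theorem

**Theorem 4.1.** *Let $k\ge2$ and $f\in\mathcal M[k(k+4)]$. Then $\mathbf c(f)$ is $Y_k$-equivalent to $U\#S_f$.*

*Proof.* There is nothing to prove in genus 0, so we assume that $g\ge1$. Regard $f$ as a mapping class of $\Sigma'$ supported in $\Sigma_1$. Its mapping cylinder is then $X:=\mathbf c(f)\,\natural\,U$.

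The group $\mathcal M(\Sigma_2)$ commutes with $f$, so it fixes $X$.

Next let $\gamma\in\Pi$, and put $\delta:=\gamma\,(f_*\gamma)^{-1}$. By (3.1),
$$\operatorname{Push}(\gamma)\,f\,\operatorname{Push}(\gamma)^{-1}=\operatorname{Push}(\delta)\,f .$$
Lemma 3.1 gives $\delta\in\Gamma_{k(k+4)+1}\Pi$. By (F1) and Proposition 3.4,
$$\operatorname{Push}(\gamma)\cdot X=\mathbf c(\operatorname{Push}\delta)\circ X\ \sim_{Y_k}\ X .$$

Thus $\mathcal N$ fixes the $Y_k$-class of $X$. By Lemma 3.2, we can apply Proposition 2.1 to $M:=\mathbf c(f)$, and the theorem follows. □

Morita proved that $f\mapsto\lambda(S_f)$ is a homomorphism on $\mathcal M[2]$ [Mor89]. The next statement extends this property to all finite-type invariants, deeper in the filtration.

**Corollary 4.2.** *Let $k\ge2$ and $f\in\mathcal M[k(k+4)]$. Twisting a compact, connected, oriented 3-manifold $N$ by $f$, along any embedded copy of $\Sigma$, gives a manifold $Y_k$-equivalent to $N\#S_f$. Moreover,*
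$$S_{fh}\sim_{Y_k}S_f\,\#\,S_h\qquad\text{for every }h\in\mathcal I .$$

*Proof.* The first statement follows from Theorem 4.1 and (2.2). For the second, we have $\mathbf c(fh)\sim_{Y_k}\mathbf c(h)\#S_f$, and we insert both sides into $S^3$ along $\jmath$. □

### 4.2. The $J_n$-equivalence relations

Let $k\ge3$ and $n\ge k(k+4)$. We define $Z_{k,n}\subset\mathcal S/Y_k$ to be the set of classes $\{S_f\}$, where $f$ runs over $\mathcal M[n]$ and the genus is arbitrary. The Casson invariant is additive and is preserved by $Y_3$-equivalence. It therefore defines a homomorphism $\lambda:\mathcal S/Y_k\to\mathbb Z$.

**Theorem 4.3.** *Let $k\ge3$ and $n\ge k(k+4)$.*

1. *The set $Z_{k,n}$ is a subgroup of $\mathcal S/Y_k$, and the restriction of $\lambda$ to it has finite kernel.*
2. *If $N'$ is $J_n$-equivalent to $N$, then $N'\sim_{Y_k}N\#S$ for some $\{S\}\in Z_{k,n}$.*
3. *If $N'\sim_{Y_k}N\#S$ for some $\{S\}\in Z_{k,n}$, then $N'$ is $J_k$-equivalent to $N$.*

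The proof of the finiteness in (1) uses three known results, which hold for $g$ large.

- The group $\mathcal M[2]/\Gamma_2\mathcal I$ is finite [Joh85].
- The kernel of $\tau_2\otimes\mathbb Q$ on $(\Gamma_2\mathcal I/\Gamma_3\mathcal I)\otimes\mathbb Q$ is a line, on which the homomorphism $f\mapsto\lambda(S_f)$ is non-zero [Mor91, Hai97].
- For $j\ge3$ and $g\ge3j$, the map $\tau_j\otimes\mathbb Q$ is injective on $(\Gamma_j\mathcal I/\Gamma_{j+1}\mathcal I)\otimes\mathbb Q$ [NW26].

*Proof.* (1) The set $Z_{k,n}$ is closed under sums, because $S_{f\natural f'}=S_f\#S_{f'}$. It is closed under inverses by Corollary 4.2.

Let $f\in\mathcal M[n]$ satisfy $\lambda(S_f)=0$. Extending $f$ by the identity to a larger surface does not change $S_f$. So we may assume that $g$ is large enough for the three results above to apply in all degrees $j\leq k$.

By the first result, some positive power of $f$ lies in $\Gamma_2\mathcal I$. Both $\tau_2$ and $\lambda$ vanish on this power, so a further power lies in $\Gamma_3\mathcal I$. We also have $\tau_j(f)=0$ for all $j<k$. Applying the third result for $j=3,\dots,k-1$, we find $m\ge1$ with $f^m\in\Gamma_k\mathcal I$.

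By (F3) and Corollary 4.2,
$$m\,\{S_f\}=\{S_{f^m}\}=0\quad\text{in }\mathcal S/Y_k .$$
So the kernel of $\lambda$ on $Z_{k,n}$ is a torsion subgroup of a finitely generated abelian group. It is therefore finite.

(2) Apply Corollary 4.2 to each of the twists leading from $N$ to $N'$, and use that $Z_{k,n}$ is a group.

(3) For $f\in\mathcal M[n]$, the manifold $N\#S_f$ is obtained from $N$ by twisting by $f$ along a Heegaard surface contained in a ball. So it is $J_n$-equivalent to $N$, and hence $J_k$-equivalent to $N$. By (F3), $Y_k$ implies $J_k$, and the claim follows. □

Identify $\Sigma$ with the boundary of a handlebody $V$ minus an open disk. For $\phi\in\mathcal M$, let $N_\phi$ be the closed manifold obtained by gluing two copies of $V$ by $\phi$.

**Corollary 4.4.** *Let $k\geq 3$ and $n\ge k(k+4)$. If $\phi,\phi'\in\mathcal M$ satisfy $\rho_n(\phi)=\rho_n(\phi')$, then there is $\{S\}\in Z_{k,n}$ such that*
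$$v(N_{\phi'})=v(N_\phi\#S)$$
*for every finite-type invariant $v$ of degree less than $k$, with values in any abelian group.*

*Proof.* The two manifolds differ by a twist along $\Sigma$ by an element of $\mathcal M[n]$. We apply Theorem 4.3 (2). □

### 4.3. The Torelli Lie algebra

Let $\mathcal I_k$ be the group of those $f\in\mathcal I$ such that $\mathbf c(f)\sim_{Y_k}U\#S$ for some $S\in\mathcal S$. For $k\geq 2$, we have
$$\mathcal M[k(k+4)]\ \subset\ \mathcal I_k\ \subset\ \mathcal M[k].$$
The first inclusion is Theorem 4.1. The second follows from (F3), because $U\#S$ acts trivially on the nilpotent quotients of $\pi$. Consequently,
$$\varprojlim_k\ \mathcal I/\mathcal I_k\ \simeq\ \varprojlim_n\ \mathcal I/\mathcal M[n].$$
In particular, the group on the left is torsion-free, although its finite stages are not in general. At the graded level, this takes the following form.

**Theorem 4.5.** *Let $k\ge3$ and $n:=(k+1)(k+5)$. Let $T_k\subset Y_k\mathcal{IC}/Y_{k+1}$ be the image of the torsion subgroup of $Y_k\mathcal S/Y_{k+1}$ under $S\mapsto U\#S$. Then $T_k$ is finite, and it is trivial for odd $k$. Moreover, $\operatorname{Gr}_k\mathbf c$ induces an $\operatorname{Sp}(H)$-equivariant homomorphism*
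$$\frac{\rho_n(\Gamma_k\mathcal I)}{\rho_n(\Gamma_{k+1}\mathcal I)}\longrightarrow\frac{Y_k\mathcal{IC}/Y_{k+1}}{T_k}.$$
*Hence, if $f\in\Gamma_k\mathcal I$ and $\{\mathbf c(f)\}\notin T_k$, then $f\in\mathcal M[j]$ and $\tau_j(f)\neq0$ for some $j$ with $k\le j<n$.*

*Proof.* The assertions about $T_k$ follow from the finite generation of $\mathcal S/Y_{k+1}$ and from (2.1).

Let $f\in\Gamma_k\mathcal I\cap\mathcal M[n]$. Theorem 4.1, applied in degree $k+1$, gives
$$\{\mathbf c(f)\}=\{U\#S_f\}\quad\text{in }Y_k\mathcal{IC}/Y_{k+1}.$$
By (F3), $S_f$ is $Y_k$-equivalent to $S^3$. For odd $k$, it is then $Y_{k+1}$-equivalent to $S^3$, by (2.1). For any $k\geq 3$, we have $\lambda(S_f)=0$, so $\{S_f\}\in Z_{k+1,n}$ has finite order by Theorem 4.3 (1). In both cases $\{\mathbf c(f)\}\in T_k$.

Since $\mathbf c(\Gamma_{k+1}\mathcal I)\subset Y_{k+1}\mathcal{IC}$, this gives the required factorization. It is equivariant by (F1).

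Finally, an element $f\in\Gamma_k\mathcal I$ with $\{\mathbf c(f)\}\notin T_k$ lies in $\mathcal M[k]$ but not in $\mathcal M[n]$. We take for $j$ the largest integer such that $f\in\mathcal M[j]$. □

**Remark 4.6.** In low degrees, the conclusion of Theorem 4.1 holds much earlier in the Johnson filtration. It holds on $\mathcal M[3]$ for $k=3$ [MM13], and on $\mathcal M[5]$ for $k=4$ [FMS, §8.2]. On the other hand, for $g\geq 4$, the torsion found in [FMS, §8.3] shows that it fails on $\mathcal M[4]$ for $k=4$. So the bound $k(k+4)$ cannot be replaced by $k$, and we do not know its optimal value. ∎
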